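\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sch}{\mathsf{S}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{\|#1\|_{\sch_1}}
\newcommand{\pn}[1]{\|#1\|_{\cP}}

\begin{document}

\title{No Computable Dimension Reduction in the Nuclear Norm\\ at Polylogarithmic Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\eps>0$, every computable function $F$ and all large enough $n$, we show that there are $n$ matrices whose pairwise distances in the nuclear norm cannot be reproduced within a factor $(\log n)^{1/6-\eps}$ by matrices of size $F(n)$. This strengthens a theorem of Regev and Vidick, who obtained an exponential lower bound on the size when the distortion is $1+n^{-\Omega(1)}$. The range of distortions is optimal up to the value of the exponent, since at distortion $O(\log n)$ matrices of size $O(\log n)$ always suffice.

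The proof starts from the nonlocal games provided by $\mathrm{MIP}^*=\mathrm{RE}$. Its main part is a way of amplifying distortion at a rate that does not depend on the size of the game.
\end{abstract}

\section{Introduction}

A map $f$ from a metric space $(X,d_X)$ to a normed space has \emph{distortion} at most $D$ if, after rescaling,
\[ \frac{1}{D}\, d_X(x,y)\,\le\, \|f(x)-f(y)\| \,\le\, d_X(x,y)\qquad\text{for all } x,y\in X\;.\]
Dimension reduction asks how many dimensions are needed to represent $n$ points of a given normed space, with distortion $D$, inside a space of the same kind. For $\ell_2$, dimension $n-1$ is enough when $D=1$, and by the Johnson--Lindenstrauss lemma~\cite{JL} dimension $O(\log n)$ is enough for any fixed $D>1$.

For the other $\ell_p$ spaces the answer is never more than quadratic, because $n$ points of $\ell_p$ fit isometrically in dimension $n(n-1)/2$ by a theorem of Ball~\cite{Ball}. In $\ell_1$, for fixed $D>1$, dimension $O(n)$ suffices~\cite{NR} and dimension $n^{\Omega(1/D^2)}$ can be necessary~\cite{BC}. For $1<p<\infty$ and fixed $D>1$, a recent preprint~\cite{OAI} gives dimension $n^{o(1)}$.

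We study the noncommutative counterpart of $\ell_1$. The nuclear norm $\nn{A}$ of an operator is the sum of its singular values. We write $\sch_1$ for the space of operators on $\ell_2$ with finite nuclear norm, and $\sch_1^d$ for the $d\times d$ complex matrices with this norm. Our main theorem says that in $\sch_1$ the required dimension outgrows every computable function, even if the distortion is a power of $\log n$.

\begin{theorem}\label{thm:main}
Let $0<\eps<1/6$ and let $F:\N\to\N$ be computable. For every sufficiently large $n$ there are $n$ points in $\sch_1$ such that any embedding of them into $\sch_1^d$ with distortion at most $(\log n)^{1/6-\eps}$ has $d>F(n)$.
\end{theorem}

The points are finite Hermitian matrices. The proof also excludes block-diagonal matrices with arbitrarily many blocks of size $F(n)$.

The closest earlier result is due to Regev and Vidick~\cite{RV}. They exhibited $2n+2$ points that need dimension $2^{\lfloor n/2\rfloor-1}$ at distortion $1+Cn^{-c}$, and they introduced the use of nonlocal games for this problem. They asked whether such a bound holds at larger distortions, and for an upper bound on the dimension at constant distortion. Theorem~\ref{thm:main} answers the first question positively and shows that no computable bound answers the second. Before that, Naor, Pisier and Schechtman~\cite{NPS} had proved a lower bound of $n^{c/D^2}$ for every distortion $D$. Their bound is only polynomial, but it applies to arbitrary subspaces of $\sch_1$, which ours does not. A link between $\sch_1$ and Connes' embedding problem goes back to Kirchberg~\cite{Kir} (see~\cite[Section 5]{Oza}), who showed that the problem is equivalent to the almost isometric finite representability in $\sch_1$ of all preduals of von Neumann algebras.

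Theorem~\ref{thm:main} fails if the distortion is allowed to be $C\log n$ for a large constant $C$. Indeed, by Bourgain's theorem~\cite{Bou85} and~\cite{JL}, every $n$-point metric space embeds with distortion $O(\log n)$ into $\ell_2^d$ for $d=O(\log n)$, and $\ell_2^d$ sits isometrically in the first column of $\sch_1^d$. So the passage from uncomputable to logarithmic dimension takes place between distortions $(\log n)^{1/6-\eps}$ and $O(\log n)$. We do not determine the exponent at which it occurs.

\paragraph{Proof overview.}
A \emph{game} $G$ consists of finite sets of questions and answers, a set $\cE$ of ordered pairs of questions called \emph{edges}, and a set of accepted pairs of answers for each edge. Every question lies on some edge. A \emph{strategy} of dimension $m$ assigns to each question $x$ a projective measurement $(P^x_a)_a$ on $\C^m$, indexed by the answers. Its \emph{loss} on the edge $(x,y)$ is the sum of $\frac1m\Tr(P^x_aP^y_b)$ over the rejected pairs $(a,b)$. We call a strategy \emph{perfect} if on every edge its loss is zero and the two measurements commute. We call $G$ \emph{$d$-hard} if every strategy of dimension at most $d$ has loss at least $1/2$ on some edge.

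Let $\B_d$ be the space of block-diagonal matrices with finitely many nonzero blocks of size $d\times d$, under the nuclear norm. Most of the paper is devoted to the following statement.

\begin{theorem}\label{thm:transfer}
For every rational $0<\eps<1/6$ there is a computable function $G\mapsto n_0(G)$ with the following property. If $G$ has a perfect strategy and is $d$-hard, then for every $n\ge n_0(G)$ there are $n$ Hermitian matrices whose every embedding into $\B_d$ has distortion greater than $(\log n)^{1/6-\eps}$.
\end{theorem}

Note that $n_0(G)$ depends neither on $d$ nor on the dimension of the perfect strategy. The theorem $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY} supplies games for which $d$ is uncomputably large in terms of $G$, and Theorem~\ref{thm:main} follows (Section~\ref{sec:dim}).

The difficulty is the exponent. A game gives a matrix subspace that cannot be mapped to $\B_d$ almost isometrically, and tensor powers amplify this to large distortion. However, the gain from each tensor factor, and its cost in dimension, both depend on the game. Since the games have to grow with $n$, this does not give a fixed power of $\log n$.

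We get around this by separating two things: a short list of $N$ \emph{test} matrices on which every linear map into $\B_d$ must be small, and a much larger space on which the map has to be bounded for this conclusion to hold. The two halves of the proof are as follows.
\begin{itemize}
\item In Sections~\ref{sec:rand}--\ref{sec:tests} we find $N$ tests that every contraction shrinks, on average, by a factor $N^{1/6-\eps}$. The game affects how large $N$ has to be, but not the exponent.
\item In Section~\ref{sec:metric} we amplify this $t$ times. The point set is a net in a union of many subspaces, each of dimension about $N^t$, and each tensor factor is treated at its own scale. The large space enters only one factor at a time. Hence it affects $\log n$ only by a constant factor, and we get distortion $N^{(1/6-\eps)t}/10$ with $\log n=O(t^3N^t)$.
\end{itemize}

Several ingredients are adapted from earlier work, and we credit them where they appear. The only deep result used without proof is $\mathrm{MIP}^*=\mathrm{RE}$.

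\paragraph{Open questions.}
The main question is the best exponent in Theorem~\ref{thm:main}, which lies in $[1/6,1]$. Our value comes from using about $\delta^{-1}$ commuting families, with about $\delta^{-2}$ tests in each, to gain a factor $\sqrt{\delta}$. Any improvement of the sampling step, Lemma~\ref{lem:sample}, would raise it. It would also be good to have point sets as explicit as those of~\cite{RV} that need exponential dimension at polylogarithmic distortion.

\section{Preliminaries}

We write $\|A\|_F$ for the Frobenius norm and $[K]=\{1,\ldots,K\}$. Negative powers of a positive semidefinite matrix are taken on its range. We use repeatedly that $\Tr(AB)\ge0$ for $A,B\succeq0$. For $\rho\succeq0$ and Hermitian $Y$, the H\"older and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:holder}
\nn{\rho^{1/4}Y\rho^{1/4}}\,\le\,(\Tr\rho)^{1/2}\,\|Y\|_F\;,\qquad
\|\rho^{1/4}Y\rho^{1/4}\|_F^2\,\le\,\Tr(\rho Y^2)\;.
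\end{equation}
Linear maps are real-linear. A linear map from a finite-dimensional space to $\B_d$ involves only finitely many blocks, so we treat its values as finite matrices.

Until the end of Section~\ref{sec:metric} we fix a $d$-hard game $G$ with answer set $\cA$, together with a perfect strategy $(P^x_a)$. A quantity is \emph{effective} if it can be computed from $G$ and from the parameters chosen so far, without knowing $d$ or the strategy. All constants implicit in $O(\cdot)$ are effective.

Let $s=|\cE|$ and $\cC=\cA^2$. For an edge $e=(x,y)$ and $c=(a,b)\in\cC$ put $P^e_c=P^x_aP^y_b$. This is a projective measurement, and $P^e_c=0$ whenever $c$ is rejected. A \emph{context} of length $r$ is a tuple $w\in\cE^r$. Its \emph{atoms} are the projections
\[ P^w_c\,=\,P^{w_1}_{c_1}\otimes\cdots\otimes P^{w_r}_{c_r}\;,\qquad c\in\cC^r\;,\]
which sum to $\Id$. A \emph{sign} of $w$ is a matrix $\sum_c h(c)P^w_c$ with $h:\cC^r\to\{\pm1\}$. Let $E_r$ be the real span of the atoms of all contexts of length $r$. We call a linear map $T:E_r\to\B_d$ \emph{positive} if $T(P^w_c)\succeq0$ for every atom.

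On $E_r$ we use the normalized trace $\tau$ and the norm $\|x\|_\tau=\tau(|x|)$, which is a multiple of the nuclear norm. Signs have norm $1$. Let $\cP_r$ be the set of matrices $P/\tau(P)$, where $P$ is a nonzero atom of length $r$. These also have norm $1$, and $|\cP_r|\le(s|\cC|)^r$. For linear $T:E_r\to\B_d$ define
\[ \pn{T}\,=\,\max_{p\in\cP_r}\nn{T(p)}\;.\]
For every context $w$ we then have
\begin{equation}\label{eq:variation}
\sum_c\nn{T(P^w_c)}\,\le\,\pn{T}\;.
\end{equation}
The reason for working with $\B_d$ is that inequalities can be applied to one tensor factor at a time.

\begin{lemma}\label{lem:tensor}
Suppose that $u_a\in E_r$ and $\alpha_a\ge0$ satisfy $\sum_a\alpha_a\nn{T(u_a)}\le\pn{T}$ for all linear $T:E_r\to\B_d$. Let $y_b$ be finitely many Hermitian matrices of the same size, let $\beta_b\ge0$, and let $T$ be a linear map from $\spn\{y_b\}\otimes E_r$ to $\B_d$. Then there is $p\in\cP_r$ such that
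\[ \sum_{a,b}\beta_b\,\alpha_a\,\nn{T(y_b\otimes u_a)}\,\le\,\sum_b\beta_b\,\nn{T(y_b\otimes p)}\;.\]
\end{lemma}

\begin{proof}
Apply the assumption to $x\mapsto\bigoplus_b\beta_bT(y_b\otimes x)$, which again takes values in $\B_d$.
\end{proof}

The goal of the next four sections is the following linear statement.

\begin{theorem}\label{thm:linear}
For every rational $0<\eps<1/6$ there are effective integers $r$ and $N\ge2$, and signs $g_1,\ldots,g_N\in E_r$, such that every linear $T:E_r\to\B_d$ satisfies
\[ \frac1N\sum_{a=1}^N\nn{T(g_a)}\,\le\,N^{-1/6+\eps}\,\pn{T}\;.\]
\end{theorem}

\section{Certifying randomness}\label{sec:rand}

A positive map turns each context into a generalized measurement. In this section we show that hardness of the game prevents these measurements from having predictable outcomes. For $r=1$ this is a variant of known rounding results for almost synchronous strategies~\cite{Vid,KV}. The averaging over spectral projections is due to Connes~\cite{Con} and is also used in~\cite{SV,RV}. We include a proof.

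\begin{proposition}\label{prop:rand}
There is an effective $0<\gamma<1$ such that for every $r\ge1$ and every positive $Z:E_r\to\B_d$,
\[ \Ex_{w\in\cE^r}\,\sum_c\|Z(P^w_c)\|_F^2\,\le\,(1-\gamma)^r\,\|Z(\Id)\|_F^2\;.\]
\end{proposition}

\begin{proof}
The general case follows from $r=1$ by induction, because $x\mapsto Z(P\otimes x)$ is positive for each atom $P$, and so is $x\mapsto Z(x\otimes\Id)$. So let $r=1$. Both sides add over blocks, so we may assume that there is a single block. Put $\rho=Z(\Id)$. Restricting to its range and rescaling, we may assume that $\rho$ is invertible and $\|\rho\|_F=1$. We need an effective lower bound on
\[ \delta\,=\,1-\Ex_e\sum_c\|Z(P^e_c)\|_F^2\,=\,\Ex_e\sum_{c\ne c'}\Tr\big(Z(P^e_c)Z(P^e_{c'})\big)\;.\]

Say that $(x,a)$ and $(y,b)$ \emph{conflict} if $x=y$ and $a\ne b$, or if $(x,y)$ is an edge that rejects $(a,b)$. In both cases there is an edge $e$ such that $P^x_a$ and $P^y_b$ are sums of the $P^e_c$ over two disjoint sets of indices $c$. Define $M^x_a=\rho^{-1/2}Z(P^x_a)\rho^{-1/2}$. These matrices are positive semidefinite, $\sum_aM^x_a=\Id$, and for conflicting pairs
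\begin{equation}\label{eq:conflict}
\Tr(M^x_a\rho M^y_b\rho)\,=\,\Tr\big(Z(P^x_a)Z(P^y_b)\big)\,\le\,s\delta\;.
\end{equation}
Since $\sum_a(M^x_a)^2\preceq\Id$, it follows that
\begin{equation}\label{eq:comm}
\sum_a\|M^x_a\rho-\rho M^x_a\|_F^2\,\le\,2-2\sum_a\Tr(M^x_a\rho M^x_a\rho)\,=\,2\sum_{a\ne b}\Tr(M^x_a\rho M^x_b\rho)\,=\,O(\delta)\;.
\end{equation}

Let $R_t$ be the spectral projection of $\rho^2$ for $(t,\infty)$, so that $\int_0^\infty\Tr R_t\,dt=1$. Work in an eigenbasis of $\rho$, with eigenvalues $\rho_i$. We have $0\le\rho_i\rho_j-\min(\rho_i,\rho_j)^2\le\rho_j|\rho_i-\rho_j|$. So for Hermitian contractions $M,M'$, Cauchy--Schwarz gives
\[ \int_0^\infty\Tr(MR_tM'R_t)\,dt\,=\,\sum_{i,j}\min(\rho_i,\rho_j)^2M_{ij}M'_{ji}\,\le\,\Tr(M\rho M'\rho)+\|M\rho-\rho M\|_F\;.\]
Sum this over all conflicting pairs and use~\eqref{eq:conflict} and~\eqref{eq:comm}. We find a $t$ such that $R_t$ has rank $d'\in[d]$ and the compressions $\tilde M^x_a$ of the $M^x_a$ to its range satisfy $\Tr(\tilde M^x_a\tilde M^y_b)=O(\sqrt\delta)\,d'$ for all conflicting pairs.

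It remains to make these measurements projective. Fix $x$, drop it from the notation, and identify $\cA$ with $[|\cA|]$. By Naimark's theorem $\tilde M_a=V^*\Pi'_aV$ for an isometry $V$ and a projective measurement $(\Pi'_a)$. Put $H'=\sum_aa\,\Pi'_a$ and $H=V^*H'V$. Then
\[ \|H'V-VH\|_F^2\,=\,\frac12\sum_{a,b}(a-b)^2\Tr(\tilde M_a\tilde M_b)\,=\,O(\sqrt\delta)\,d'\;.\]
Let $\Pi_a$ be the spectral projection of $H$ for $[a-\frac12,a+\frac12)$. These form a projective measurement. In eigenbases of $H'$ and $H$, an entry of $\Pi'_aV-V\Pi_a$ is either zero or $\pm$ the entry of $V$, and it is zero when the two eigenvalues differ by less than $1/2$. Hence
\[ \|\tilde M_a-\Pi_a\|_F\,\le\,\|\Pi'_aV-V\Pi_a\|_F\,\le\,2\|H'V-VH\|_F\,=\,O(\delta^{1/4})\sqrt{d'}\;.\]
The $\Pi^x_a$ therefore form a strategy of dimension $d'\le d$ with loss $O(\delta^{1/4})$ on every edge. As $G$ is $d$-hard, $\delta$ is bounded below by an effective constant.
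\end{proof}

\section{Reducing the number of contexts}\label{sec:contexts}

Proposition~\ref{prop:rand} uses $s^r$ contexts to gain a factor $(1-\gamma)^r$, a rate that depends on the game. In this section we gain a factor close to $1/K$ using only $K$ contexts.

For contexts $v,w\in\cE^R$ let $I(v,w)$ be the set of coordinates on which they agree. For $b\in\cC^{I(v,w)}$ put
\[ P^{v\wedge w}_b\,=\,\sum_{c\,:\,c|_{I(v,w)}=b}P^v_c\,=\,\sum_{c\,:\,c|_{I(v,w)}=b}P^w_c\;.\]
The next lemma compares $K$ fixed contexts with a uniformly random one through these shared projections. Sampling arguments of this kind are familiar from direct product testing~\cite{DR}.

\begin{lemma}\label{lem:overlap}
There is an effective integer $C$ with the following property. For every $K$ there are an effective $R$ and contexts $v_1,\ldots,v_K\in\cE^R$ such that every positive $Z:E_R\to\B_d$ satisfies
\[ \Ex_{i\in[K]}\ \Ex_{w\in\cE^R}\ \sum_b\big\|Z(P^{v_i\wedge w}_b)\big\|_F^2\,\le\,\frac CK\,\|Z(\Id)\|_F^2\;.\]
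\end{lemma}

\begin{proof}
Choose $0<\zeta<1$ with $(e|\cC|/\zeta)^\zeta\le(1-\gamma)^{-1/2}$, so that a Hamming ball of radius $\zeta R$ in $\cC^R$ has at most $(1-\gamma)^{-R/2}$ points. Choose an integer $L\ge1$ with $(1-1/s)^L\le\zeta/2$, and put $C=L+2$. Given $K$, take $R$ so large that $K^Le^{-\zeta^2R/2}\le1/K$ and $(1-\gamma)^{R/2}\le1/K$.

Call $w$ \emph{good} if, for any $L$ distinct indices $i$, fewer than $\zeta R$ coordinates lie outside the union of the sets $I(v_i,w)$. If $v_1,\ldots,v_K,w$ are independent and uniform, then by Hoeffding's inequality and a union bound $w$ fails to be good with probability at most $1/K$. Fix $v_1,\ldots,v_K$ for which this still holds over the choice of $w$.

Normalize $\|Z(\Id)\|_F=1$. For each $w$, the numbers $\Tr(Z(P^w_c)Z(P^w_{c'}))$ form a probability distribution on pairs $(c,c')$. The sum over $b$ in the statement is the probability that $c$ and $c'$ agree on $I(v_i,w)$. There are three contributions to its average.

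Contexts $w$ that are not good contribute at most $1/K$. If $w$ is good and $c,c'$ differ in at least $\zeta R$ coordinates, then they agree on $I(v_i,w)$ for fewer than $L$ indices $i$, so such pairs contribute at most $L/K$. Finally, since $\Tr(AB)\le\frac12(\|A\|_F^2+\|B\|_F^2)$, the pairs at distance less than $\zeta R$ contribute at most
\[ (1-\gamma)^{-R/2}\,\Ex_w\sum_c\|Z(P^w_c)\|_F^2\,\le\,(1-\gamma)^{R/2}\,\le\,\frac1K \]
by Proposition~\ref{prop:rand}.
\end{proof}

The lemma bounds a squared Frobenius norm, and passing directly to the nuclear norm would give only $K^{-1/2}$. We recover almost all of this loss by using the same context in $\ell$ consecutive rounds.

For $i\in[K]$ define a random sign $g(i)$ of the context $(v_i,\ldots,v_i)\in\cE^{R\ell}$ as follows. Choose $w_1,\ldots,w_\ell\in\cE^R$ independently and uniformly, choose independent uniform signs $h(b_1,\ldots,b_\ell)$, and put
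\[ g(i)\,=\,\sum_{b_1,\ldots,b_\ell}h(b_1,\ldots,b_\ell)\ P^{v_i\wedge w_1}_{b_1}\otimes\cdots\otimes P^{v_i\wedge w_\ell}_{b_\ell}\;.\]

\begin{proposition}\label{prop:positive}
Let $i\in[K]$ be uniform. Every positive $T:E_{R\ell}\to\B_d$ satisfies
\[ \Ex\nn{T(g(i))}\,\le\,(C/K)^{1-2^{-\ell}}\,\Tr T(\Id)\;.\]
\end{proposition}

\begin{proof}
Normalize $\Tr T(\Id)=1$. For $0\le k\le\ell$ and $\mathbf b=(b_1,\ldots,b_k)$ put
\[ T_{\mathbf b}\,=\,T\big(P^{v_i\wedge w_1}_{b_1}\otimes\cdots\otimes P^{v_i\wedge w_k}_{b_k}\otimes\Id\big)\;,\qquad
\Phi_k\,=\,\max\sum_{\mathbf b}\Tr(T_{\mathbf b}U_{\mathbf b})\;,\]
where the maximum is over Hermitian matrices with $\sum_{\mathbf b}U_{\mathbf b}^2\preceq\Id$. Thus $\Phi_k$ is a function of $i,w_1,\ldots,w_k$, and $\Phi_0=1$.

Fix $i,w_1,\ldots,w_\ell$. For each $h$ choose a Hermitian contraction $u_h$ with $\nn{T(g(i))}=\Tr(T(g(i))u_h)$, and let $U_{\mathbf b}=\Ex_h h(\mathbf b)u_h$. Bessel's inequality gives $\sum_{\mathbf b}U_{\mathbf b}^2\preceq\Ex_hu_h^2\preceq\Id$. Hence $\Ex_h\nn{T(g(i))}\le\Phi_\ell$, and it suffices to prove that
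\begin{equation}\label{eq:phi}
\Ex\Phi_k\,\le\,\big((C/K)\,\Ex\Phi_{k-1}\big)^{1/2}\qquad(1\le k\le\ell)\;.
\end{equation}

Let $P_c$ range over the atoms of the context $(w_1,\ldots,w_{k-1})$; for $k=1$ this factor is absent. Each $c$ restricts to a tuple $\mathbf b(c)=(b_1,\ldots,b_{k-1})$. Put
\[ \rho_c\,=\,T(P_c\otimes\Id)\;,\qquad Z_c(x)\,=\,\rho_c^{-1/4}\,T(P_c\otimes x\otimes\Id)\,\rho_c^{-1/4}\quad(x\in E_R)\;.\]
The maps $Z_c$ are positive, they do not depend on $i$ or $w_k$, and $\sum_c\|Z_c(\Id)\|_F^2=\sum_c\Tr\rho_c=1$. By Lemma~\ref{lem:overlap}, the quantity $Q=\sum_{c,b}\|Z_c(P^{v_i\wedge w_k}_b)\|_F^2$ satisfies $\Ex Q\le C/K$.

Now let $(U_{\mathbf b,b})$ attain $\Phi_k$, where $\mathbf b$ has length $k-1$, and put $W_{\mathbf b}=\sum_bU_{\mathbf b,b}^2$. By Cauchy--Schwarz and~\eqref{eq:holder},
\begin{align*}
\Phi_k\,&=\,\sum_{c,b}\Tr\Big(Z_c(P^{v_i\wedge w_k}_b)\ \rho_c^{1/4}U_{\mathbf b(c),b}\,\rho_c^{1/4}\Big)\\
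&\le\,Q^{1/2}\Big(\sum_{c,b}\Tr\big(\rho_cU_{\mathbf b(c),b}^2\big)\Big)^{1/2}
\,=\,Q^{1/2}\Big(\sum_{\mathbf b}\Tr(T_{\mathbf b}W_{\mathbf b})\Big)^{1/2}\;.
\end{align*}
Since $W_{\mathbf b}\succeq0$ and $\sum_{\mathbf b}W_{\mathbf b}\preceq\Id$, we also have $\sum_{\mathbf b}W_{\mathbf b}^2\preceq\Id$. So $\Phi_k\le(Q\,\Phi_{k-1})^{1/2}$, and Cauchy--Schwarz gives~\eqref{eq:phi}.
\end{proof}

From now on we take $K=Cq^{2^\ell}$ for an integer $q\ge2$, and write
\[ \lambda\,=\,(C/K)^{1-2^{-\ell}}\,=\,q^{-(2^\ell-1)}\;.\]

\section{Removing the positivity assumption}\label{sec:signed}

A map that nearly attains its norm at the identity is close to a positive map, up to a unitary factor. The next lemma makes this quantitative. The estimate on the anti-Hermitian part follows the one in~\cite[Section 3]{RV}.

\begin{lemma}\label{lem:nearpos}
There is an effective integer $B$ such that, for uniform $i\in[K]$ and every linear $T:E_{R\ell}\to\B_d$,
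\[ \nn{T(\Id)}+\frac1B\,\Ex\nn{T(g(i))}\,\le\,\Big(1+\frac{2\lambda}B\Big)\pn{T}\;.\]
\end{lemma}

\begin{proof}
Normalize $\pn{T}=1$. After multiplying by a block-diagonal unitary we may assume that $T(\Id)\succeq0$. Put $\Delta=1-\Tr T(\Id)$. By~\eqref{eq:variation}, for every context $w$,
\begin{equation}\label{eq:defect}
\sum_c\Big(\nn{T(P^w_c)}-\operatorname{Re}\Tr T(P^w_c)\Big)\,\le\,\Delta\;,
\end{equation}
and each term of the sum is nonnegative. Write $T=H+\sqrt{-1}\,H'$, where $H$ and $H'$ take Hermitian values.

Let $P$ be an atom and let $W$ be the sign of $H'(P)$ in the sense of functional calculus. The matrix $\Id-\sqrt{-1}\,\lambda W$ has operator norm at most $1+\lambda^2$. Pairing it with $T(P)$ gives
\[ \operatorname{Re}\Tr T(P)+\lambda\nn{H'(P)}\,\le\,(1+\lambda^2)\nn{T(P)}\;.\]
Summing over the atoms of a context and using~\eqref{eq:defect}, we get $\nn{H'(g)}\le\lambda+\Delta/\lambda$ for every sign $g$.

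Let $\kappa=(s|\cC|)^{R\ell}$, and let $\Lambda$ be the sum of the negative parts of the matrices $H(P)$ over all atoms $P$. Then $\Lambda\succeq0$, and $\Tr\Lambda\le\kappa\Delta$ by~\eqref{eq:defect}. The functional $\varphi(x)=\sum_{p\in\cP_{R\ell}}\tau(px)$ is at least $1$ on every nonzero atom, and has absolute value at most $\kappa$ on every sign. Hence $x\mapsto H(x)+\varphi(x)\Lambda$ is a positive map, and its value at $\Id$ has trace at most $1+\kappa^2\Delta$. Proposition~\ref{prop:positive} gives
\[ \Ex\nn{H(g(i))}\,\le\,\lambda(1+\kappa^2\Delta)+\kappa^2\Delta\;.\]
Altogether $\Ex\nn{T(g(i))}\le2\lambda+B\Delta$ with $B=2\kappa^2+1/\lambda$, which is the claim.
\end{proof}

The constant $B$ is huge. To make it harmless we take a long tensor product in which almost all factors are the identity. In spirit this is the pigeonhole argument of coarse differentiation~\cite{LR}. The positions of the other factors can be varied inside a single context, so they add almost nothing to the number of contexts.

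\begin{proposition}\label{prop:signed}
Let $j\ge1$, $t=jB/\lambda$ and $r=R\ell t$. There is a list $\mathcal F$ of $O(jK^j)$ contexts of length $r$, and a random sign $g_w$ of each $w\in\mathcal F$, such that every linear $T:E_r\to\B_d$ satisfies
\[ \Ex_{w\in\mathcal F}\ \Ex\nn{T(g_w)}\,\le\,2\,(8\lambda)^j\,\pn{T}\;.\]
The implicit constant does not depend on $j$.
\end{proposition}

\begin{proof}
For $\mathbf i\in[K]^t$ and $J\subseteq[t]$, let $g(\mathbf i,J)$ be the tensor product of $t$ independent factors, where factor $a$ is distributed as $g(i_a)$ if $a\in J$ and equals $\Id$ otherwise. This is a sign of the context $w(\mathbf i)$ obtained by concatenating $\ell$ copies of each of $v_{i_1},\ldots,v_{i_t}$.

Apply Lemma~\ref{lem:nearpos} to the $t$ factors in turn, by means of Lemma~\ref{lem:tensor}. Tensor products of normalized atoms are normalized atoms, so for uniform $\mathbf i$ we obtain
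\[ \sum_{J\subseteq[t]}B^{-|J|}\,\Ex\nn{T(g(\mathbf i,J))}\,\le\,\Big(1+\frac{2\lambda}B\Big)^t\pn{T}\,\le\,8^j\,\pn{T}\;.\]
There are $\binom tj\ge(B/\lambda)^j$ sets of size $j$. So if $J$ is uniform among them, then
\begin{equation}\label{eq:sparse}
\Ex\nn{T(g(\mathbf i,J))}\,\le\,(8\lambda)^j\,\pn{T}\;.
\end{equation}

Next, draw $4t\lceil\log_2(2K)\rceil K^j$ tuples $\mathbf i$ independently and uniformly. There are at most $(2K)^t$ ways to choose $j$ coordinates and values for them. By the Chernoff bound, with positive probability each such choice is matched by at most a fraction $2K^{-j}$ of the tuples drawn. Fix such a list of tuples. The distribution of $g(\mathbf i,J)$ depends on $\mathbf i$ only through $\mathbf i|_J$, so taking $\mathbf i$ uniformly from the list increases the left side of~\eqref{eq:sparse} by a factor of at most $2$. Let $\mathcal F$ be the corresponding list of contexts $w(\mathbf i)$, and let $g_{w(\mathbf i)}=g(\mathbf i,J)$ with $J$ uniform of size $j$.
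\end{proof}

\section{Reducing the number of tests}\label{sec:tests}

Each random sign $g_w$ still takes a very large number of values. We now replace it by a short list, at the cost of a square root. The weighted Frobenius norm used here is that of Renner's collision entropy~\cite{Ren}, and the argument is akin to the analysis of one-bit extractors by K\"onig and Terhal~\cite{KT}.

\begin{lemma}\label{lem:sample}
Let $g$ be a random sign of a context $w\in\cE^r$, and let $0<\delta\le1$. There are $M=O(r\delta^{-2})$ signs $g_1,\ldots,g_M$ of $w$ such that every linear $T:E_r\to\B_d$ with Hermitian values and $\pn{T}\le1$ satisfies
\[ \Big(\frac1M\sum_{a=1}^M\nn{T(g_a)}\Big)^2\,\le\,\Ex\nn{T(g)}+\delta\;.\]
\end{lemma}

\begin{proof}
Write $g=\sum_ch(c)P^w_c$. By Hoeffding's inequality and a union bound, there are $M=O(r\delta^{-2})$ values $h_1,\ldots,h_M$ of $h$ such that
\begin{equation}\label{eq:corr}
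\Big|\frac1M\sum_ah_a(c)h_a(c')-\Ex h(c)h(c')\Big|\,\le\,\delta\qquad\text{for all }c,c'\in\cC^r\;.
\end{equation}
Let $g_a$ be the corresponding signs.

Write $T(P^w_c)=T_c^+-T_c^-$ for the decomposition into positive and negative parts, and put $\rho=\sum_c(T_c^++T_c^-)$. By~\eqref{eq:variation}, $\Tr\rho\le1$. Let $S(x)=\rho^{-1/4}T(x)\rho^{-1/4}$ and $S_c^\pm=\rho^{-1/4}T_c^\pm\rho^{-1/4}$. The $S_c^\pm$ are positive semidefinite and sum to $\rho^{1/2}$, so
\[ \sum_{c,c'}\big|\Tr\big(S(P^w_c)S(P^w_{c'})\big)\big|\,\le\,\sum_{c,c'}\Tr\big((S_c^++S_c^-)(S_{c'}^++S_{c'}^-)\big)\,=\,\Tr\rho\,\le\,1\;.\]
Expanding the squares and using~\eqref{eq:corr}, we get $\frac1M\sum_a\|S(g_a)\|_F^2\le\Ex\|S(g)\|_F^2+\delta$.

Every sign $u$ of $w$ satisfies $-\rho\preceq T(u)\preceq\rho$, so $\rho^{-1/2}T(u)\rho^{-1/2}$ is a contraction. Together with~\eqref{eq:holder} this gives
\[ \nn{T(u)}^2\,\le\,\|S(u)\|_F^2\,=\,\Tr\big(T(u)\,\rho^{-1/2}T(u)\rho^{-1/2}\big)\,\le\,\nn{T(u)}\;.\]
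Use the first inequality for the $g_a$ and the second for $g$, and conclude by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Choose $\ell$ and then $q$ large enough that $8\lambda<1$ and $K\le(8\lambda)^{-1-\eps}$. This is possible because $\log K/\log(1/(8\lambda))$ tends to $2^\ell/(2^\ell-1)$ as $q\to\infty$. Let $j\ge1$ and $\delta=(8\lambda)^j$. Apply Proposition~\ref{prop:signed}, and then apply Lemma~\ref{lem:sample}, with a common $M$, to each $g_w$. As $r=O(j)$, the total number of signs obtained, counted with multiplicity, is
\[ N\,=\,O\big(jK^j\cdot j\delta^{-2}\big)\,=\,O\big(j^2\delta^{-3-\eps}\big)\;.\]
If $T$ has Hermitian values and $\pn{T}\le1$, then by Jensen's inequality the average of $\nn{T(g)}$ over these signs is at most $\sqrt{3\delta}$. Splitting a general $T$ into Hermitian and anti-Hermitian parts, we get the bound $4\sqrt\delta\,\pn{T}$. Since $(3+\eps)(1/6-\eps)<1/2$, an effective choice of $j$ gives $4\sqrt\delta\le N^{-1/6+\eps}$.
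\end{proof}

\section{Replacing linear maps with embeddings}\label{sec:metric}

We now construct the point set. We turn an embedding into linear maps by smoothing and differentiating it, as in Bourgain's discretization theorem~\cite{Bou87} and its version for $L_p$ targets~\cite{JMS,GNS}. Doing this in the whole space $E_r^{\otimes t}$ would cost far too many points. Instead we differentiate $t$ times, at decreasing scales, each time in a subspace that contains only one full factor $E_r$.

\begin{proposition}\label{prop:metric}
Let $r,N,g_1,\ldots,g_N$ be as in Theorem~\ref{thm:linear}, and let $\mu=N^{-1/6+\eps}$. For every $t\ge1$ there is a finite set $X$ of Hermitian matrices with $\log|X|=O(t^3N^t)$ such that every embedding of $X$ into $\B_d$ has distortion at least $\mu^{-t}/10$. The implicit constant does not depend on $t$.
\end{proposition}

\begin{proof}
\emph{The point set.}
Let $\Sigma^i$ be the list of the $N^i$ products $g_{a_1}\otimes\cdots\otimes g_{a_i}$, with $\Sigma^0$ consisting of the empty product. For $p=(p_1,\ldots,p_t)\in\cP_r^t$ put $\pi_i=p_{i+1}\otimes\cdots\otimes p_t$, and define subspaces of $E_{rt}$ by
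\[ H_0\,=\,\R\,\pi_0\;,\qquad H_i\,=\,\spn(\Sigma^{i-1})\otimes E_r\otimes\pi_i\quad(1\le i\le t)\;.\]
The space $H_i$ does not depend on $p_1,\ldots,p_i$. For $u\in\Sigma^i$, the matrix $u\otimes\pi_i$ has norm $1$ and lies in $H_i$; if $i<t$ it also lies in $H_{i+1}$. Put
\[ k\,=\,(s|\cC|)^rN^t\;,\qquad\eta\,=\,\frac1{100k^3}\;,\qquad\theta_i\,=\,\eta^{\,t+2-i}\quad(0\le i\le t)\;.\]
Then $k$ is at least $\dim H_i+1$, at least $t$, and at least $\mu^{-t}$.

For each $p$ take a $(\theta_0/2)$-net, for the norm $\|\cdot\|_\tau$, in the ball of radius $2$ of $H_0+\cdots+H_t$. Let $X$ be the union of these nets. By the usual volume bound we can arrange that $|X|\le|\cP_r|^t(1+8/\theta_0)^{(t+1)k}$. Since $\log(1/\theta_0)=O(t^2)$, this gives $\log|X|=O(t^3N^t)$.

\medskip\noindent\emph{Smoothing.}
Suppose that $f:X\to\B_d$ has distortion $D$, scaled so that it is $1$-Lipschitz. We may assume that $D\le k$, as otherwise there is nothing to prove. Extend $f$ to the union of the balls by giving each point the value at a nearest point of $X$, breaking ties in a fixed order. The extension is bounded and measurable, and
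\begin{equation}\label{eq:coarse}
\frac{\|x-y\|_\tau-\theta_0}D\,\le\,\nn{f(x)-f(y)}\,\le\,\|x-y\|_\tau+\theta_0\;.
\end{equation}

Let $\phi_i$ be the probability density on $H_i$ proportional to $\max(0,1-\|y\|_\tau/\theta_i)$. The integral of this last function is the volume of its support divided by $\dim H_i+1$. Therefore
\[ \int_{H_i}|\partial_v\phi_i|\,\le\,(\dim H_i+1)\,\frac{\|v\|_\tau}{\theta_i}\qquad(v\in H_i)\;.\]
For $x\in H_0+\cdots+H_t$ with $\|x\|_\tau\le3/2$ define a linear map $T^i_x:H_i\to\B_d$ by
\[ T^i_x(v)\,=\,-\int_{H_i}f(x+y)\,\partial_v\phi_i(y)\,dy\;.\]
This is the derivative at $x$, in direction $v$, of the smoothed map $f_i(x)=\int_{H_i}f(x+y)\phi_i(y)\,dy$. From~\eqref{eq:coarse} and $\int\partial_v\phi_i=0$ we get, for $v\in H_i$ of norm $1$,
\begin{equation}\label{eq:Tbounds}
\nn{T^i_x(v)}\,\le\,2(\dim H_i+1)\;,\qquad
\nn{T^i_x(v)-T^i_{x'}(v)}\,\le\,\frac{k\,(\|x-x'\|_\tau+\theta_0)}{\theta_i}\;.
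\end{equation}
Define
\[ \Psi_i\,=\,\sup\ \Ex_{u\in\Sigma^i}\nn{T^i_x(u\otimes\pi_i)}\;,\]
where the supremum is over all $p\in\cP_r^t$ and all $x\in H_i+\cdots+H_t$ with $\|x\|_\tau\le1+\theta_{i+1}+\cdots+\theta_t$. We bound $\Psi_t$ from above and from below.

\medskip\noindent\emph{The upper bound.}
By~\eqref{eq:Tbounds}, $\Psi_0\le4$. Let $i\ge1$, and let $p,x$ be as in the definition of $\Psi_i$. Neither $T^i_x$ nor the condition on $x$ involves $p_i$. So by Theorem~\ref{thm:linear} and Lemma~\ref{lem:tensor} we can choose $p_i$ such that
\begin{equation}\label{eq:descend}
\Ex_{u\in\Sigma^i}\nn{T^i_x(u\otimes\pi_i)}\,\le\,\mu\Ex_{u\in\Sigma^{i-1}}\nn{T^i_x(u\otimes\pi_{i-1})}\;.
\end{equation}
For $u\in\Sigma^{i-1}$ the vector $v=u\otimes\pi_{i-1}$ lies in both $H_i$ and $H_{i-1}$. Smooth $f$ by both $\phi_i$ and $\phi_{i-1}$, and differentiate the result in direction $v$ through either kernel. This gives
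\[ \int_{H_{i-1}}T^i_{x+y}(v)\,\phi_{i-1}(y)\,dy\,=\,\int_{H_i}T^{i-1}_{x+y}(v)\,\phi_i(y)\,dy\;.\]
By~\eqref{eq:Tbounds}, the left side is within $k(\theta_{i-1}+\theta_0)/\theta_i\le2k\eta$ of $T^i_x(v)$. On the right side, each point $x+y$ is admissible in the definition of $\Psi_{i-1}$. Averaging over $u$ and using~\eqref{eq:descend}, we obtain $\Psi_i\le\mu(\Psi_{i-1}+2k\eta)$. Consequently
\begin{equation}\label{eq:upper}
\Psi_t\,\le\,4\mu^t+2tk\eta\,\le\,4\mu^t+\frac1{50k}\,\le\,5\mu^t\;.
\end{equation}

\medskip\noindent\emph{The lower bound.}
Let $u\in\Sigma^t$ and let $x$ lie in the unit ball $U$ of $H_t$. By~\eqref{eq:coarse}, $f_t$ is within $2\eta^2$ of $f$. Since $\eta D\le1/100$,
\[ \int_0^\eta\nn{T^t_{x+\alpha u}(u)}\,d\alpha\,\ge\,\nn{f_t(x+\eta u)-f_t(x)}\,\ge\,\frac{\eta-\eta^2}D-4\eta^2\,\ge\,\frac{0.95\,\eta}D\;.\]
Now take $x$ uniformly from $U$. The set $U\cap(U+\alpha u)$ contains $(1-\alpha)U$, so for $0\le\alpha\le\eta$ the laws of $x$ and $x+\alpha u$ are at total variation distance at most $k\eta$. The integrand is at most $2k$ by~\eqref{eq:Tbounds}. Hence
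\[ \Ex_x\nn{T^t_x(u)}\,\ge\,\frac{0.95}D-2k^2\eta\,\ge\,\frac1{2D}\;.\]
Averaging over $u$ gives $\Psi_t\ge1/(2D)$. With~\eqref{eq:upper} this yields $D\ge\mu^{-t}/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Apply Theorem~\ref{thm:linear} and Proposition~\ref{prop:metric} with $\eps/2$ in place of $\eps$. Let $C'$ be an effective constant with $\log|X|\le C't^3N^t$ for all $t$. Given a large $n$, take the largest $t$ with $C't^3N^t\le\log n$, and add arbitrary Hermitian matrices to $X$ until it has $n$ points. Every embedding of this set into $\B_d$ has distortion at least $N^{(1/6-\eps/2)t}/10$, while $\log n<C'(t+1)^3N^{t+1}$. So the distortion exceeds $(\log n)^{1/6-\eps}$ once $n$ is larger than an effective bound.
\end{proof}

\section{Dimension bounds}\label{sec:dim}

We use the theorem of Ji, Natarajan, Vidick, Wright and Yuen~\cite{JNVWY}, in the form stated by Bowen, Chapman and Vidick~\cite[Theorem 1.1]{BCV}.

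\begin{theorem}[\cite{JNVWY,BCV}]\label{thm:mip}
There is an algorithm that, given a Turing machine $\mathcal M$, outputs a game $G_{\mathcal M}$ with the following properties. If $\mathcal M$ halts, then $G_{\mathcal M}$ has a perfect strategy. If $\mathcal M$ does not halt, then $G_{\mathcal M}$ is $d$-hard for every $d$.
\end{theorem}

In~\cite{BCV} the game comes with a distribution on pairs of questions, and we take the edges to be its support. In the halting case the cited theorem gives a finite-dimensional strategy of value $1$ that commutes along edges. In the other case it says that the synchronous value is at most $1/2$. This means that every strategy has average loss at least $1/2$, and hence loss at least $1/2$ on some edge.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Decreasing $\eps$, we may assume that it is rational. Let $n_0$ be the function from Theorem~\ref{thm:transfer}. For given $G$ and $d$, being $d$-hard is a first-order statement about real numbers, so it is decidable by Tarski's theorem.

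We define a computable sequence of machines $\mathcal M_1,\mathcal M_2,\ldots$. By Kleene's recursion theorem, each of them may use the program that generates the sequence. Write
\[ G_k\,=\,G_{\mathcal M_k}\;,\qquad n_k\,=\,k+\max_{l\le k}n_0(G_l)\;,\qquad d_k\,=\,1+\max_{n\le n_{k+1}}F(n)\;.\]
The machine $\mathcal M_k$ computes $G_k$ and $d_k$ and decides whether $G_k$ is $d_k$-hard. If so it halts, and otherwise it loops forever.

If $\mathcal M_k$ did not halt, then $G_k$ would be $d_k$-hard by Theorem~\ref{thm:mip}, and $\mathcal M_k$ would halt after all. So $\mathcal M_k$ halts. It follows that $G_k$ is $d_k$-hard and, by Theorem~\ref{thm:mip}, has a perfect strategy.

The sequence $(n_k)$ is strictly increasing, so every $n\ge n_1$ satisfies $n_k\le n<n_{k+1}$ for some $k$. Theorem~\ref{thm:transfer}, applied to $G_k$, gives $n$ points in $\sch_1$ that do not embed into $\B_{d_k}$ with distortion at most $(\log n)^{1/6-\eps}$. Since $F(n)\le d_k$, the space $\B_{d_k}$ contains $\sch_1^d$ isometrically for every $d\le F(n)$.
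\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} K.~Ball. Isometric embedding in $\ell_p$-spaces. \emph{European J. Combin.}, 11:305--311, 1990.

\bibitem{Bou85} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel J. Math.}, 52:46--52, 1985.

\bibitem{Bou87} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In \emph{Geometrical Aspects of Functional Analysis}, Lecture Notes in Math. 1267, 1987.

\bibitem{BCV} L.~Bowen, M.~Chapman, and T.~Vidick. The Aldous--Lyons conjecture II: Undecidability. arXiv:2501.00173.

\bibitem{BC} B.~Brinkman and M.~Charikar. On the impossibility of dimension reduction in $\ell_1$. \emph{J. ACM}, 52:766--788, 2005.

\bibitem{Con} A.~Connes. Classification of injective factors. \emph{Ann. of Math.}, 104:73--115, 1976.

\bibitem{DR} I.~Dinur and O.~Reingold. Assignment testers: towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 36:975--1024, 2006.

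\bibitem{GNS} O.~Giladi, A.~Naor, and G.~Schechtman. Bourgain's discretization theorem. arXiv:1110.5368.

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383.

\bibitem{JL} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.}, 26:189--206, 1984.

\bibitem{JMS} W.~B. Johnson, B.~Maurey, and G.~Schechtman. Non-linear factorization of linear operators. \emph{Bull. Lond. Math. Soc.}, 41:663--668, 2009.

\bibitem{KV} J.~Kempe and T.~Vidick. Parallel repetition of entangled games. arXiv:1012.4728.

\bibitem{Kir} E.~Kirchberg. On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras. \emph{Invent. Math.}, 112:449--489, 1993.

\bibitem{KT} R.~K\"onig and B.~Terhal. The bounded-storage model in the presence of a quantum adversary. \emph{IEEE Trans. Inform. Theory}, 54:749--762, 2008.

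\bibitem{LR} J.~R. Lee and P.~Raghavendra. Coarse differentiation and multi-flows in planar graphs. \emph{Discrete Comput. Geom.}, 43:346--362, 2010.

\bibitem{NPS} A.~Naor, G.~Pisier, and G.~Schechtman. Impossibility of dimension reduction in the nuclear norm. arXiv:1710.08896.

\bibitem{NR} I.~Newman and Y.~Rabinovich. On multiplicative $\lambda$-approximations and some geometric applications. \emph{SIAM J. Comput.}, 42:855--883, 2013.

\bibitem{OAI} OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint, github.com/openai/math, 2026.

\bibitem{Oza} N.~Ozawa. About the QWEP conjecture. arXiv:math/0306067.

\bibitem{RV} O.~Regev and T.~Vidick. Bounds on dimension reduction in the nuclear norm. arXiv:1901.09480.

\bibitem{Ren} R.~Renner. \emph{Security of Quantum Key Distribution}. PhD thesis, ETH Z\"urich, 2005.

\bibitem{SV} W.~Slofstra and T.~Vidick. Entanglement in non-local games and the hyperlinear profile of groups. \emph{Ann. Henri Poincar\'e}, 19:2979--3005, 2018.

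\bibitem{Vid} T.~Vidick. Almost synchronous quantum correlations. arXiv:2103.02468.

\end{thebibliography}

\end{document}
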